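\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\p}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Oo}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\Ss}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Rational normal quintics and discriminant 62]{Nets of quadrics, a congruence of rational normal quintics and the cubic fourfolds of discriminant 62}
\author{Claude}
\date{Autonomous unpublished manuscript}

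\begin{abstract}
We prove that $X\times\p^1$ is rational for every smooth cubic fourfold $X$ of discriminant $62$, the first admissible value for which rationality is unknown. The general such $X$ is an explicit covariant of a net of quadrics in $\p^5$. It parametrizes a family of rational normal quintic curves, exactly one of which passes through a general point of $\p^5$. No computer calculation is used.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\mathcal C_d$ be the Hassett divisor of smooth complex cubic fourfolds of discriminant $d$. Its members have an associated K3 surface when $d$ is \emph{admissible}, that is for $d=14,26,38,42,62,74,78,\ldots$, see \cite{Has}. They are rational for $d=14$ by \cite{Fano,BD,BRS}, for $d=26,38$ by \cite{RS1}, and for $d=42$ by the work of Russo and Staglian\`o on trisecant flops \cite{RS}.

The general picture has changed since then. The very general cubic fourfold is irrational \cite{KKPY}, and the Hodge structure of a rational one is integrally related to that of a K3 surface \cite{Gue}. On the other hand, according to \cite{OAI} the very general member of $\mathcal C_d$ is irrational for all sufficiently large admissible $d$, contrary to Kuznetsov's conjecture. The sequence of rational divisors is therefore finite, and $d=62$ is the first value to examine. Cubics in $\mathcal C_{62}$ have universally trivial $\mathrm{CH}_0$ by \cite{Voi} and unirational parametrizations of odd degree by \cite{Odd}. We show that a single factor $\p^1$ makes them rational.

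\begin{main}
For every smooth cubic fourfold $X$ in $\mathcal C_{62}$, the product $X\times\p^1$ is rational. If $X$ is general in $\mathcal C_{62}$, there is a dominant rational map $\p^5\dashrightarrow X$ whose general fiber is a rational normal quintic curve.
\end{main}

We do not decide whether $X$ itself is rational, and we prove nothing about $d=74,78$. The only possible improvement on the number of factors $\p^1$ is rationality itself.

In \cite{RS1,RS} a cubic is realized as a rational section of a congruence of curves in $\p^5$. Here it is the parameter space of the congruence. The closest precedent is the Pfaffian case \cite{BD}, where the projectivization of a rank two bundle on $X$ is birational to $\p^5$ and the curves are lines. We use instead a rank two reflexive sheaf $\A$, which fails to be locally free along a plane sextic lying on a Veronese surface. The method is unrelated to the universal torsors used in \cite{TZ} to construct stably rational cubics.

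The construction starts from a net of quadrics $(q_1,q_2,q_3)$ on a six-dimensional vector space $U$. A smooth conic identifies the net with $\mathfrak{so}_3$. If $J_1,J_2,J_3$ are the skew matrices of the five-dimensional irreducible representation of $\mathfrak{so}_3$, then $\sum J_i\otimes q_i$ is a skew matrix of size $30$. The conics for which it is singular form the cubic $X$. A vector in its kernel is a $5\times6$ matrix, whose maximal minors give a point of $\p^5$. In this way we get a diagram
\[
X\xleftarrow{\ \pi\ }\p(\A)\overset{\psi}{\dashrightarrow}\p^5,
\]
and a Chern class computation shows that $\psi$ is birational. The same matrix for the three-dimensional representation is classical: its Pfaffian is Toeplitz's invariant of the net, see \cite{Ott}.

Section \ref{s1} collects some linear algebra. In Section \ref{s2} we construct $X$ and prove that it is smooth, by deforming an example with $\mathrm{SO}_3$ symmetry. In Section \ref{s3} we show that these cubics are dense in $\mathcal C_{62}$. Section \ref{s4} contains the proof of birationality.

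\section{Preliminaries}\label{s1}

\subsection{Results on cubic fourfolds and on specialization}\label{known}
We work over $\C$ and use the following facts.
\begin{enumerate}
\item The divisor $\mathcal C_{62}$ is irreducible of dimension $19$. It consists of the smooth cubics $X$ such that $H^{2,2}(X,\mathbb Z)$ has a primitive rank two sublattice of discriminant $62$ containing $h^2$, where $h$ is the hyperplane class \cite{Has}.
\item On a smooth cubic fourfold, the category $\langle\Oo,\Oo(1),\Oo(2)\rangle^\perp$ has Serre functor $[2]$, see \cite{Kuz}.
\item In a smooth projective family, the locus of rational fibers is a countable union of closed subsets of the base \cite{KT}.
\item Every smooth plane curve is the determinant of a symmetric matrix of linear forms. This is Dixon's theorem, see \cite{Bea}.
\end{enumerate}

\subsection{Matrices which are self-adjoint with respect to a conic}
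Let $\Sigma$, $\Lambda$ and $\g$ be the spaces of symmetric, skew and traceless $3\times3$ matrices. The group $\mathrm{SL}_3$ acts on $\Sigma$ and $\Lambda$ by $M\mapsto gMg^t$, and on $\g$ by conjugation. We write $A_0$ for the traceless part of a matrix $A$. The equivariant operation
\[
A\cdot M=AM-MA^t\qquad(A\in\g)
\]
sends $\Sigma$ to $\Lambda$ and $\Lambda$ to $\Sigma$.

Every $\Omega\in\Lambda$ is the cross product with a vector $\omega$. Let $\Omega_1,\Omega_2,\Omega_3$ correspond to the standard basis, and put $s(\Omega,\Omega')=\omega^ts\,\omega'$ for $s\in\Sigma$. For symmetric matrices $\sigma$ and $s$ we have
\begin{align}
\tr\bigl(\sigma\,(A\cdot\Omega)\bigr)&=\tr\bigl((\sigma A-A^t\sigma)\Omega\bigr),\label{id1}\\
\tr\bigl(\adj(s)\,(A\cdot\Omega)\bigr)&=-2\,s(\Omega,A\cdot s).\label{id2}
\end{align}
By equivariance and homogeneity it suffices to check \eqref{id2} at $s=I$, where it follows from \eqref{id1}.

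Let $V=\{[ww^t]\}\simeq\p^2$ be the Veronese surface in $\p(\Sigma)=\p^5$. We write $\Oo_V(1)$ for $\Oo_{\p^2}(1)$. On $\p(\Sigma)$ consider the maps
\[
\alpha:\g\otimes\Oo\to\Lambda\otimes\Oo(1),\quad A\mapsto A\cdot s,
\qquad
\beta:\Sigma\otimes\Oo\to\Oo(2),\quad M\mapsto\tr(\adj(s)M).
\]
The image of $\beta$ is $\mathcal I_V(2)$. We set
\[
\Ss_s=\ker\alpha_s=\{A\in\g:\ As\text{ is symmetric}\}.
\]

\begin{lema}\label{cokalpha}
We have $\coker\alpha\simeq\Oo_V(3)$. In particular, $\dim\Ss_s=5$ if $\rk s\ge2$.
\end{lema}
\begin{proof}
By equivariance we may work on the slice $s=\diag(1,s')$, with $s'$ symmetric of size two. The elementary matrices $E_{21}$ and $E_{31}$ map to generators of $\langle\Omega_2,\Omega_3\rangle$. Modulo these, the image of $\alpha$ is generated by the matrices $A's'-s'A'^t$, with $A'$ arbitrary of size two. Their entries generate the ideal of the entries of $s'$. So the cokernel is a line bundle on $V$. At $s=ww^t$ the quotient map is $\Omega\mapsto\omega^tw$, which identifies this line bundle with $\Oo_V(3)$.
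\end{proof}

A $3\times3$ matrix is \emph{derogatory} if it is the sum of a scalar and a matrix of rank at most one. Otherwise it is \emph{regular}. The centralizer in $\g$ of a regular $A\in\g$ has basis $A,(A^2)_0$. For a subspace $T\subset\g$ put
\[
Z(T)=\{\sigma\text{ symmetric}:\ \sigma A\text{ is symmetric for all }A\in T\},\qquad r(T)=6-\dim Z(T).
\]
By \eqref{id1}, $r(T)$ is the dimension of the span of $T\cdot\Lambda$.

Suppose that $\rk s\ge2$ and $T\subset\Ss_s$. Then $\adj(s)\in Z(T)$ by \eqref{id2}, and there is an injection
\begin{equation}\label{inj}
Z(T)/\langle\adj(s)\rangle\hookrightarrow\{A'\in\Ss_s:\ [A',T]=0\},\qquad\sigma\mapsto(s\sigma)_0.
\end{equation}
Indeed, $s\sigma s$ is symmetric, $s\sigma A=sA^t\sigma=As\sigma$ for $A\in T$, and $s\sigma$ is scalar only if $\sigma$ is proportional to $\adj(s)$.

\begin{lema}\label{linalg}
Let $T\subset\g$ be a subspace and let $s\in\Sigma$ have rank at least two.
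\begin{enumerate}
\item[(i)] We have $r(\langle A\rangle)=3$ for $A$ regular and $r(\langle A\rangle)=2$ for $A\neq0$ derogatory. If $\dim T\ge2$, then $r(T)\ge3$. If $\dim T\ge3$ and $T$ contains a regular element, then $r(T)\ge4$.
\item[(ii)] The derogatory elements of $\Ss_s$ form a cone of dimension three. If $\rk s=3$, this cone is irreducible and spans $\Ss_s$.
\item[(iii)] If $T\subset\Ss_s$, $\dim T\ge3$ and $r(T)\le4$, then $\dim T=3$ and $T$ contains a regular element. For fixed $s$, such subspaces depend on at most two parameters.
\end{enumerate}
\end{lema}
\begin{proof}
(i) If $A$ is regular, then $Z(\langle A\rangle)=\sigma_0\,\C[A]$ for an invertible symmetric matrix $\sigma_0$. If $Z(T)$ contains $\sigma_0$ and $\sigma_0A$, then $T$ commutes with $A$, so $\dim T\le2$. If $A=v\lambda^t+cI$ is not scalar, then $Z(\langle A\rangle)=\{\sigma:\sigma v\in\C\lambda\}$. This space has dimension four and determines $v$ and $\lambda$ up to scalars. All the assertions follow.

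(ii) The matrix $v\lambda^ts$, with $v\ne 0$, is symmetric if and only if $s\lambda\in\C v$. So the cone consists of the matrices $(s\lambda\lambda^t)_0$ and, when $\rk s=2$, of the matrices $(v\lambda^t)_0$ with $s\lambda=0$.

(iii) By \eqref{inj}, $T$ lies in the centralizer $\mathfrak z\subset\g$ of a nonzero $A'\in\Ss_s$. Since $\dim T\ge3$, the matrix $A'$ is derogatory and $\dim\mathfrak z=4$. Up to conjugation, $\mathfrak z$ consists either of the traceless block diagonal matrices of type $(2,1)$, or of the upper triangular matrices with diagonal $(a,-2a,a)$. In both cases the commutators of elements of $\mathfrak z$ have a one-dimensional common kernel, and the derogatory elements of $\mathfrak z$ lie in the union of a line and an irreducible quadric.

If $A,B\in\Ss_s$, then $[A,B]s$ is skew. So $\mathfrak z\subset\Ss_s$ would give $[\mathfrak z,\mathfrak z]s=0$, and then $\rk s\le1$. Hence $T=\mathfrak z\cap\Ss_s$ is a hyperplane of $\mathfrak z$. It therefore contains a regular element. It is determined by $[A']$, which depends on two parameters by (ii).
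\end{proof}

\section{The cubic fourfold associated to a net of quadrics}\label{s2}

\subsection{A linear complex on the space of conics}
Let $\dim U=6$. A \emph{net} is an element $q=\sum\Omega_i\otimes q_i$ of $\Lambda\otimes\Sym^2U^*$. We regard each $q_i$ as a symmetric map $U\to U^*$ and put
\[
q_w=\sum w_iq_i,\qquad\Gamma=\{\det q_w=0\}\subset V.
\]
Define
\[
\kappa_q(A\otimes u)=\sum_i(A\cdot\Omega_i)\otimes q_iu,\qquad
\gamma(\Omega\otimes u)=-2\sum_is(\Omega_i,\Omega)\,q_iu .
\]
By \eqref{id2}, the following diagram on $\p(\Sigma)$ commutes:
\begin{equation}\label{square}
\begin{CD}
\g\otimes U\otimes\Oo@>{\alpha}>>\Lambda\otimes U\otimes\Oo(1)\\
@V{\kappa_q}VV@VV{\gamma}V\\
\Sigma\otimes U^*\otimes\Oo@>{\beta}>>U^*\otimes\Oo(2).
\end{CD}
\end{equation}
At $s=I$, both $\ker\alpha_I$ and $\ker\beta_I$ are the space $\Ss_I$ of traceless symmetric matrices, and $A\cdot\Omega=[A,\Omega]$ for $A\in\Ss_I$. So $\kappa_q$ restricts to a map
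\[
D_q:\Ss_I\otimes U\longrightarrow\Ss_I\otimes U^*,
\]
which is skew with respect to the trace form. We call $q$ \emph{good} if $\Gamma\ne V$ and $D_q$ is invertible. This is an open condition, and Subsection \ref{example} gives an example.

\begin{prop}\label{complex}
Let $q$ be good. Then $K=\ker\kappa_q$ has dimension $12$, and $\alpha$ induces a complex
\begin{equation}\label{cx}
K\otimes\Oo\xrightarrow{\ \varphi\ }\Lambda\otimes U\otimes\Oo(1)\xrightarrow{\ \gamma\ }U^*\otimes\Oo(2)
\end{equation}
with the following properties.
\begin{enumerate}
\item[(i)] $\coker\gamma=\coker\bigl(q_w:U\otimes\Oo_V(3)\to U^*\otimes\Oo_V(4)\bigr)$.
\item[(ii)] The complex is generically a short exact sequence, and its determinant is the square of a cubic form $f_q$.
\item[(iii)] The dual complex is a resolution
\begin{equation}\label{res}
0\to\Oo(-2)^{6}\to\Oo(-1)^{18}\to K^*\otimes\Oo\to\A\to0
\end{equation}
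of a pure sheaf $\A$ whose support is $X_q=\{f_q=0\}$. Moreover, $X_q$ contains every point of $\Gamma$.
\end{enumerate}
\end{prop}
\begin{proof}
The image of $\kappa_q$ contains $\ker\beta_I\otimes U^*$, and $\beta_I\kappa_q=\gamma_I\alpha_I$ is surjective. So $\kappa_q$ is surjective and $\dim K=48-36=12$. By \eqref{square}, the image of $\gamma$ contains $U^*\otimes\mathcal I_V(2)$. At $s=ww^t$ we have $\gamma(\Omega\otimes u)=-2(\omega^tw)q_wu$. This proves (i).

Outside $V$ the maps $\alpha$ and $\beta$ are surjective, so there \eqref{cx} is quasi-isomorphic to
\[
\kappa_q:\ker\alpha\otimes U\to\ker\beta\otimes U^*.
\]
Pull this back by the smooth surjection $\mathrm{SL}_3\to\{\det s\ne0\}\subset\p(\Sigma)$, $g\mapsto[gg^t]$. It becomes the skew map $D_{g^{-1}q}$, which is invertible at $g=1$. The determinant of \eqref{cx} is thus a nonzero form of degree $18-12=6$, and it vanishes to even order along every prime divisor other than $\{\det s=0\}$. Since $\det s$ has odd degree, the order along that divisor is even too. This proves (ii).

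The maps $\gamma$ and $\varphi$ drop rank in codimension four and one, respectively. So the dual complex is exact by the criterion of \cite{BE}, and $\mathcal Ext^2(\A,\Oo)=\coker\gamma$ is supported on $\Gamma$. Hence $\Gamma$ lies in the support of $\A$, and every associated point of $\A$ has codimension one. This proves (iii).
\end{proof}

The hypersurface $X_q$ depends algebraically on the good net $q$, since the spaces $K$ form a vector bundle over the set of good nets.

\subsection{An example with $\mathrm{SO}_3$ symmetry}\label{example}
Let $U=\Sym^5\C^2$, regarded as a representation of $\Lambda=\mathfrak{so}_3\simeq\mathfrak{sl}_2$. Its invariant symplectic form turns the action of $\Omega_i$ into a symmetric form $q_i^0$. The net $q^0$ is invariant, and $\det q^0_w$ is a nonzero multiple of $(w^tw)^3$.

\begin{lema}\label{ex}
The net $q^0$ is good, and $X_{q^0}$ has equation
\[
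f_0=315\,e_1^3-1728\,e_1e_2+7168\,e_3,
\]
where the $e_i$ are the elementary symmetric functions of the eigenvalues of $s$. Its singular points lie on the curve $C=\{[ww^t]:w^tw=0\}$.
\end{lema}
\begin{proof}
Let $J_3,J_\pm$ and $S_3,S_\pm$ be the standard weight, raising and lowering operators on $\Ss_I$ and on $U$. The weights are $j=-2,\dots,2$ on $\Ss_I$ and $k=-\frac52,\dots,\frac52$ on $U$. At $s=\diag(1,1,\mu^2)$ with $\mu\ne0$, the skew map in the proof of Proposition \ref{complex} is, up to a nonzero scalar,
\[
J_+\otimes S_-+J_-\otimes S_++2\mu\,J_3\otimes S_3 .
\]
It preserves the total weight $m=j+k$ and is tridiagonal on each weight space. The diagonal entries are $2\mu jk$. The product of the two entries linking $(j,k)$ and $(j+1,k-1)$ is
\[
\bigl(6-j(j+1)\bigr)\bigl(\tfrac{35}4-k(k-1)\bigr).
\]
The blocks of weights $m$ and $-m$ have the same determinant, and we find:
\[
\begin{array}{c|l|l|l}
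m&\text{diagonal}/\mu&\text{products}&\text{determinant}\\\hline
9/2&10&&10\mu\\
7/2&5,\,6&20&10(3\mu^2-2)\\
5/2&0,\,3,\,2&30,\,32&-60\mu\\
3/2&-5,\,0,\,1,\,-2&30,\,48,\,36&-60(7\mu^2-18)\\
1/2&-10,\,-3,\,0,\,-1,\,-6&20,\,48,\,54,\,32&840\mu(15\mu^2-26)
\end{array}
\]
No determinant vanishes at $\mu=1$, so $q^0$ is good. Up to a scalar,
\[
f_0(\diag(1,1,\lambda))=(3\lambda-2)(7\lambda-18)(15\lambda-26)=315\lambda^3-1566\lambda^2+2308\lambda-936.
\]
Being $\mathrm{SO}_3$-invariant, $f_0$ is a combination of $e_1^3$, $e_1e_2$ and $e_3$. Substituting $e_1=\lambda+2$, $e_2=2\lambda+1$, $e_3=\lambda$ gives the stated coefficients.

Now write $s=xI+y$ with $y$ traceless. Then
\[
f_0=121x^3-992\,x\tr(y^2)+\tfrac{7168}3\tr(y^3),
\]
and a singular point satisfies
\[
31\,xy=112\,(y^2)_0,\qquad 363\,x^2=992\tr(y^2).
\]
Here $y\ne0$, and the first equation shows that $y$ is derogatory. So $y=(ww^t)_0$ for some $w\neq0$. With $n=w^tw$ we have $(y^2)_0=\frac n3y$ and $\tr(y^2)=\frac23n^2$. The first equation gives $x=\frac{112}{93}n$, and the second then forces $n=x=0$.
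\end{proof}

\subsection{Smoothness of the general cubic}

\begin{prop}\label{smooth}
For a general net $q$, the cubic $X_q$ is smooth and $X_q\cap V$ is, as a scheme, the smooth plane sextic $\Gamma$.
\end{prop}
\begin{proof}
For general $q$ the curve $\Gamma$ is smooth, so $f_q(ww^t)$ is a scalar multiple of $\det q_w$ by Proposition \ref{complex}(iii). By continuity this holds for every good net. Since $f_0(ww^t)=315(w^tw)^3\ne0$, we can normalize $f_q$ near $q^0$ so that
\[
f_q(ww^t)=\det q_w .
\]
This gives the second assertion.

Take a general net $q^1$ and write $f_{q^0+\varepsilon q^1}=f_{q^0}+\varepsilon g_\varepsilon$. Let $\widehat C$ be the affine cone over $C$ minus the origin. It is a single $\mathrm{SO}_3$-orbit. It is parametrized by $t\in\C^2\setminus\{0\}$, with $w=w(t)$ quadratic in $t$. For such $w$ the form $q^0_w$ has corank one, with kernel spanned by $t^5\in U$. By equivariance its adjugate is a fixed nonzero multiple of $t^5\otimes t^5$. Hence, up to a nonzero constant,
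\[
g_0(ww^t)=q^1_{w(t)}(t^5,t^5).
\]
This is a general binary form of degree $12$. It has distinct roots, so $g_0|_{\widehat C}$ has no critical point.

Every $\theta\in\mathfrak{so}_3$ defines a linear vector field on $\Sigma$ which kills $f_{q^0}$. So for $\varepsilon\ne0$ all the forms $\theta g_\varepsilon$ vanish at any singular point of $X_{q^0+\varepsilon q^1}$. Suppose such points exist for arbitrarily small $\varepsilon\neq0$. By Lemma \ref{ex} they have a limit on $C$, and all the forms $\theta g_0$ vanish there. Since $\widehat C$ is an orbit, this gives a critical point of $g_0|_{\widehat C}$, a contradiction.
\end{proof}

\section{A rigid sheaf of rank two and the divisor $\mathcal C_{62}$}\label{s3}

From now on $q$ is general and $X=X_q$. The curve $\Gamma\subset X$ has degree $12$ and genus $10$.

\begin{lema}\label{local}
The sheaf $\A$ is a reflexive $\Oo_X$-module of rank two, locally free outside $\Gamma$. Near a point of $\Gamma$ it is the cokernel of $(x_1,x_2,x_3):\Oo_X\to\Oo_X^3$, where the $x_i$ generate the ideal of $\Gamma$. The sheaf $M=\mathcal Ext^1_X(\A,\Oo_X)$ is a line bundle of degree $3$ on $\Gamma$.
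\end{lema}
\begin{proof}
At the generic point of $X$, the sheaf $\A$ has length two and is the cokernel of a skew matrix of even size. So it is free of rank two over $\Oo_X$ there. Being pure, $\A$ is an $\Oo_X$-module. By \eqref{res} and Proposition \ref{complex}(i), its projective dimension over $\Oo_X$ is zero outside $\Gamma$ and one along $\Gamma$.

By duality $M=(\coker\gamma)\otimes\Oo_{\p^5}(-3)$. Since $\Gamma$ is smooth, $\coker\gamma$ is a line bundle on it. Its Euler characteristic is $6(15-10)=30$, so its degree is $39$ and $\deg M=39-36=3$. As $M$ is locally cyclic, a minimal local resolution of $\A$ has the form $0\to\Oo_X\to\Oo_X^3$, and its entries generate the annihilator of $M$. Such a cokernel is reflexive.
\end{proof}

We fix a locally free resolution $0\to\mathcal E_1\to\mathcal E_0\to\A\to0$ on $X$.

\begin{lema}\label{chern}
The Chern classes of $\A$ satisfy
\[
c_1=4h,\qquad c_2h^2=20,\qquad c_2^2=154,\qquad c_3h=12,\qquad c_4=3 .
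\]
Moreover $\A$ is stable and $\Ext^1_X(\A,\A)=0$.
\end{lema}
\begin{proof}
On the bundle of lines in $\mathcal E_1$, the map $\Oo(-1)\to\mathcal E_0$ vanishes transversally along a copy of $\Gamma$, on which $\Oo(1)$ restricts to $M$. Pushing forward gives $c_3(\A)=[\Gamma]$ and $c_4(\A)=\deg M=3$. The same argument for $\mathcal B=\A(-2)$ gives $c_4(\mathcal B)=3+24=27$.

From \eqref{res},
\[
\chi(\mathcal B(t))=\tfrac14(t^3-t)(t+6)=2\chi(\Oo_X(t))-4t^2-6t-2 .
\]
We have $h^4=3$ and $\operatorname{td}(X)=1+\frac32h+\frac54h^2+\frac34h^3+\frac13h^4$. Riemann--Roch therefore gives
\[
c_1(\mathcal B)=0,\qquad c_2(\mathcal B)h^2=8,\qquad\operatorname{ch}_3(\mathcal B)h=6,\qquad\operatorname{ch}_4(\mathcal B)=-1 .
\]
As $12\operatorname{ch}_4(\mathcal B)=c_2(\mathcal B)^2-2c_4(\mathcal B)$, we get $c_2(\mathcal B)^2=42$. The stated values follow from $c_2(\A)=c_2(\mathcal B)+4h^2$.

By \eqref{res}, the sheaves $\A(-1)$, $\A(-2)$ and $\A(-3)$ have no cohomology. In particular $H^0(\mathcal B)=0$, so $\A$ is stable and hence simple. Also $\A(-1)\in\langle\Oo,\Oo(1),\Oo(2)\rangle^\perp$. By Serre duality in this category and by Riemann--Roch,
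\[
2-\dim\Ext^1_X(\A,\A)=\chi(\mathcal B,\mathcal B)=4-5\,c_2(\mathcal B)h^2+4\operatorname{ch}_4(\mathcal B)+c_2(\mathcal B)^2=2. \qedhere
\]
\end{proof}

\begin{thm}\label{C62}
The divisor $\mathcal C_{62}$ is the closure of the locus of the cubics $X_q$, with $q$ a general net of quadrics in $\p^5$.
\end{thm}
\begin{proof}
The lattice $\langle h^2,c_2(\A)\rangle$ has discriminant $3\cdot154-20^2=62$. It is primitive because $62$ is squarefree. Hence $[X_q]\in\mathcal C_{62}$.

A fixed cubic carries only finitely many rigid stable sheaves with a given Hilbert polynomial, since they are isolated points of a moduli space of finite type. The sheaf $\A$ determines $\Gamma$ as the locus where it is not locally free. So $X_q$ determines $\Gamma$ up to finitely many choices. By Dixon's theorem $\Gamma$ is a general plane sextic, which has $19$ moduli. The cubics $X_q$ therefore have $19$ moduli too, and $\mathcal C_{62}$ is irreducible of that dimension.
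\end{proof}

\section{The congruence of quintics and the rationality of $X\times\p^1$}\label{s4}

\subsection{The rank of the tautological tensor}
Let
\[
P=\operatorname{Proj}\Sym\A=\bigl\{([s],[u])\in\p(\Sigma)\times\p(K):\ u\in\Ss_s\otimes U\bigr\},
\]
with projection $\pi:P\to X$. By Lemma \ref{local}, $\pi$ is a Zariski locally trivial $\p^1$-bundle outside $\Gamma$. Over a neighbourhood of a point of $\Gamma$, the variety $P$ has equation $\sum x_iy_i=0$ in $X\times\p^2$. So $P$ is a smooth irreducible fivefold, birational to $X\times\p^1$. The subvariety $R=\pi^{-1}(\Gamma)$ is a $\p^2$-bundle over $\Gamma$, of codimension two in $P$.

We regard $u\in\g\otimes U$ as a linear map $U^*\to\g$, $\xi\mapsto u(\xi)$. Its rank is at most five on $P\setminus R$.

\begin{prop}\label{rank}
At every point of $P$ we have $\rk u\ge3$. In $P\setminus R$, the locus $\rk u=3$ has dimension at most two and the locus $\rk u=4$ has dimension at most three.
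\end{prop}
\begin{proof}
Let $T\subset\Ss_s$ be the image of $u$ and let $\rho=\dim T$. Write $u=\sum_{a=1}^\rho A_a\otimes u_a$, where $A_1,\dots,A_\rho$ is any basis of $T$ and $u_1,\dots,u_6$ is a suitable basis of $U$.

\emph{Step 1.} There are no subspaces of $U$ of dimensions two and three which are orthogonal to each other for all the $q_i$. Indeed, pairs of such subspaces meeting in dimension $0,1,2$ depend on $17,15,11$ parameters, and orthogonality imposes $18,18,15$ conditions on $q$.

The equation $\kappa_qu=0$ gives $r(T)$ independent linear relations among the $3\rho$ vectors $q_iu_a\in U^*$, $a\le\rho$. We apply Lemma \ref{linalg}(i). If $\rho=1$, then $u_1$ lies in the kernel of a pencil of quadrics of the net, so $\Gamma$ contains a line of $V\simeq\p^2$, which is false. If $\rho=2$, the vectors span a space of dimension at most three. If $\rho=3$ and $r(T)\ge5$, they span a space of dimension at most four. Both contradict the previous paragraph. Hence $\rho\ge3$, and $r(T)\le4$ when $\rho=3$.

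\emph{Step 2.} We now assume $\rk s\ge2$ and count parameters. Suppose that a family of pairs $([s],[u])$ has dimension $a$, and that for each of them $\kappa_qu=0$ imposes at least $b$ linear conditions on $q$. Then for general $q$ the family meets $P$ in dimension at most $a-b$. For fixed $T$, the point $[u]$ depends on $6\rho-1$ parameters.

Put $T_j=\langle A_1,\dots,A_j\rangle$. The number of conditions is at least
\begin{equation}\label{cartan}
r(T_1)+\dots+r(T_\rho)+(6-\rho)\,r(T).
\end{equation}
Indeed, the equations are $\sum_{a,i}q_i(u_a,u_j)\,A_a\cdot\Omega_i=0$ for $j=1,\dots,6$. The unknowns $q_i(u_a,u_j)$ with $a\le\min(j,\rho)$ occur only in the first $j$ equations. So the system is block triangular, with diagonal blocks of the ranks in \eqref{cartan}.

If $\rho=3$, Lemma \ref{linalg}(iii) applies. The pairs depend on at most $5+2+17=24$ parameters. Taking $A_1$ regular, \eqref{cartan} is at least $3+3+4+12=22$. The locus therefore has dimension at most two.

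\emph{Step 3.} Let $\rho=4$, and suppose first that the derogatory elements have codimension at least two in $T$. Let $\sigma\in\Sigma^*\otimes U$ annihilate $\kappa_qu$ for every $q$. Taking $q=\Omega\otimes\xi^2$ and using \eqref{id1}, we see that $\sigma(\xi)u(\xi)$ is symmetric for all $\xi\in U^*$. By \eqref{inj}, wherever $u(\xi)$ is regular we have
\[
(s\sigma(\xi))_0=a(\xi)\,u(\xi)+b(\xi)\,(u(\xi)^2)_0 .
\]
The functions $a$ and $b$ are regular outside codimension two, hence polynomial. They are homogeneous of degrees $0$ and $-1$, so $a$ is constant and $b=0$. By \eqref{inj} again, the space of such $\sigma$ has dimension at most $1+6$. There are thus at least $36-7=29$ conditions, against at most $5+4+23=32$ parameters.

In the remaining case, Lemma \ref{linalg}(ii) shows that $\rk s=2$ and that the hyperplane $T\subset\Ss_s$ contains a three-dimensional component of the derogatory cone. So $T$ depends on at most one parameter, and the pairs depend on at most $4+1+23=28$. Here $T$ contains a regular element, and $r(T)\ge5$ by Lemma \ref{linalg}(iii). Hence \eqref{cartan} is at least $3+3+4+5+10=25$. In both cases the locus has dimension at most three.
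\end{proof}

In particular $u$ has rank five at a general point of $P$. Its kernel defines a rational map
\[
\psi:P\dashrightarrow\p(U^*)=\p^5 .
\]

\subsection{A vector bundle with top Chern number one}
Let $H=\pi^*h$ and let $\zeta$ be the pull-back to $P$ of the hyperplane class of $\p(K)$. By Lemma \ref{cokalpha} and Proposition \ref{smooth}, the map $\alpha$ gives an exact sequence on $P$:
\begin{equation}\label{S}
0\to\Ss\to\g\otimes\Oo_P\to\Lambda\otimes\Oo_P(H)\to i_*L\to0 .
\end{equation}
Here $i:R\to P$ is the inclusion and $L$ is the pull-back of $\Oo_V(3)|_\Gamma$, which has degree $18$. Since $i_*L$ has projective dimension two, $\Ss$ is locally free of rank five.

\begin{prop}\label{c5}
We have $c_5(\Ss(\zeta))=1$.
\end{prop}
\begin{proof}
The variety $P$ is the zero locus of a regular section of $\mathcal E_1^*(\zeta)$ on $\operatorname{Proj}\Sym\mathcal E_0$. Writing $c_k=c_k(\A)$, we deduce that
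\[
\sum_{k\ge0}\pi_*\zeta^{k+1}=(1-c_1+c_2-c_3+c_4)^{-1}.
\]
By Lemma \ref{chern},
\begin{gather*}
H^4\zeta=3,\qquad H^3\zeta^2=12,\qquad H^2\zeta^3=(c_1^2-c_2)h^2=28,\\
H\zeta^4=(c_1^3-2c_1c_2+c_3)h=44,\qquad
\zeta^5=c_1^4-3c_1^2c_2+c_2^2+2c_1c_3-c_4=55 .
\end{gather*}

Let $N$ be the normal bundle of $R$ in $P$. In codimension two, Riemann--Roch without denominators \cite[\S15.3]{Ful} reads $c(i_*L')=1-i_*\bigl(c(N^*\otimes L')^{-1}\bigr)$ for a line bundle $L'$ on $R$. Hence \eqref{S} gives
\begin{equation}\label{total}
c(\Ss(\zeta))=\frac{(1+\zeta)^8}{(1+\zeta+H)^3}\Bigl(1-i_*\bigl(c(N^*\otimes L(\zeta))^{-1}\bigr)\Bigr).
\end{equation}
The degree five part of the fraction is
\[
\zeta^5-3H\zeta^4+6H^2\zeta^3-10H^3\zeta^2+15H^4\zeta=55-132+168-120+45=16 .
\]

It remains to compute the contribution of $R$. Let $F$ be the class of a fiber of $R\to\Gamma$, so that $F^2=0$, $F\zeta^2=1$ and $H|_R=12F$. Differentiating the presentation of $\A$ along $\Gamma$ gives $N_{\Gamma/X}\simeq\A|_\Gamma\otimes M$. Since $\deg N_{\Gamma/X}=36+18=54$, the rank three bundle $\A|_\Gamma$ has degree $45$. The local equation of $P$ gives an exact sequence on $R$:
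\[
0\to N\to\pi^*(\A|_\Gamma\otimes M)\to\pi^*M(\zeta)\to0 .
\]
As $c_1(L\otimes\pi^*M^{-1})=15F$, we obtain
\[
c(N^*\otimes L(\zeta))=\frac{(1+\zeta+15F)^3-45F(1+\zeta)^2}{1+15F}=\frac{(1+\zeta)^3}{1+15F}.
\]
The term to be subtracted in \eqref{total} is therefore
\[
\int_R\frac{(1+15F)(1+\zeta)^5}{(1+\zeta+12F)^3}=\int_R(1+15F)\bigl((1+\zeta)^2-36F(1+\zeta)\bigr)=15 .
\]
Thus $c_5(\Ss(\zeta))=16-15=1$.
\end{proof}

\subsection{The congruence and the proof of the Main Theorem}

\begin{thm}\label{bir}
For a general net $q$, the map $\psi:P\dashrightarrow\p^5$ is birational. It sends a general fiber of $\pi$ isomorphically onto a rational normal quintic.
\end{thm}
\begin{proof}
Consider the incidence variety
\[
\mathcal J=\bigl\{([s],[u],[\xi])\in P\times\p(U^*):\ u(\xi)=0\bigr\}.
\]
Its fiber over a point of $P$ is a linear space of dimension $5-\rk u$. By Proposition \ref{rank} it is the union of three parts:
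\begin{enumerate}
\item[(a)] the graph of $\psi$ over the rank five locus of $P\setminus R$, which is irreducible of dimension five;
\item[(b)] the part over the rest of $P\setminus R$, of dimension at most four;
\item[(c)] the part over $R$, whose fibers have dimension at most two. Its components have dimension at most five, and a component of dimension five dominates $R$.
\end{enumerate}
In particular, the fiber of $\mathcal J$ over a general $[\xi]\in\p^5$ is finite.

For $\xi\in U^*$, the section $u(\xi)$ of $\g\otimes\Oo_P(\zeta)$ is killed by $\alpha$, so it is a section of $\Ss(\zeta)$. Its zero locus as a section of $\Ss(\zeta)$ is contained in the fiber of $\mathcal J$ over $[\xi]$, and the two agree outside $R$. For general $\xi$ this zero locus is finite, so by Proposition \ref{c5} it is a single reduced point.

As $\xi$ varies, these points sweep out an irreducible subvariety of $\mathcal J$ which is birational to $\p^5$. It has dimension five, so it is dense in (a) or in a component of (c). In the second case $\p^5$ would dominate $R$, and hence the curve $\Gamma$ of genus $10$, which is impossible. So the graph of $\psi$ maps birationally to $\p^5$.

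By Proposition \ref{rank}, a general fiber of $\pi$ misses the locus $\rk u\le4$. On such a fiber $u$ defines a surjection $U^*\otimes\Oo_{\p^1}\to\Oo_{\p^1}(1)^5$, whose kernel is $\Oo_{\p^1}(-5)$. The dual sequence gives $U\simeq H^0(\Oo_{\p^1}(5))$. So $\psi$ embeds the fiber by the complete linear system of degree five.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Theorem \ref{C62}, a general cubic $X$ in $\mathcal C_{62}$ is isomorphic to $X_q$ for a general net $q$. By Theorem \ref{bir}, the variety $X\times\p^1$, which is birational to $P$, is rational. The same theorem shows that the general fiber of $\pi\circ\psi^{-1}:\p^5\dashrightarrow X$ is a rational normal quintic.

Now consider the family of the products $X\times\p^1$ over the irreducible variety of smooth cubic forms of discriminant $62$. Its rational fibers form a countable union of closed subsets by \cite{KT}, and this union contains a dense open set. Hence every fiber is rational.
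\end{proof}

\begin{cor}
For every $X$ in $\mathcal C_{62}$ the Hilbert square $X^{[2]}$ is rational. A general $X$ in $\mathcal C_{62}$ has a unirational parametrization of degree five.
\end{cor}
\begin{proof}
The Hilbert square is birational to $X\times\p^4$, see \cite{GS}. For the second assertion, restrict $\pi\circ\psi^{-1}$ to a general hyperplane of $\p^5$.
\end{proof}

\end{document}
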